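# Nonparametric Graph Selection in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study recovery of the conditional independence graph of a density on $[0,1]^p$ whose logarithm is a sum of $s$-smooth functions of at most $r$ variables. We show that the smallest edge strength allowing exact recovery is of order
$$
\sqrt{\frac{\log p}{n}}+\Bigl(\frac{\sqrt{\log p}}{n}\Bigr)^{2s/(4s+r)} .
$$
This holds for all $s>0$ and $r\ge2$, and upper and lower bounds agree up to constants. No irrepresentable, faithfulness or correlation decay condition is needed. The selector is built on an $\ell_1$-constrained estimator with convex loss, and it can be computed in polynomial time.

*Key words and phrases:* Conditional independence, contraction inequality, graphical model, minimax separation rate, variable selection.

## 1. A Review of Earlier Results

Let $X=(X_1,\ldots,X_p)$ have a positive continuous density $\pi$ on $[0,1]^p$. Its graph has the edge set
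$$
\mathcal E_0:=\bigl\{\{j,k\}:\ X_j\text{ and }X_k\text{ are dependent given all other variables}\bigr\}.
$$
The graph selection problem is to find $\mathcal E_0$ from independent copies of $X$, where $p$ may far exceed the sample size.

Much is known for parametric models. Meinshausen and Bühlmann (2006) treat the Gaussian model and Ravikumar, Wainwright and Lafferty (2010) the Ising model, both under conditions of irrepresentable type. Lower bounds are in Santhanam and Wainwright (2012). For discrete variables, an $\ell_1$-bound on the interactions at each node can replace irrepresentability; see Klivans and Meka (2017) and Wu, Sanghavi and Dimakis (2019). Shah, Shah and Wornell (2021) and Smedira et al. (2026) consider continuous exponential families with a fixed finite basis. The latter paper points out that information-theoretic bounds are lacking there.

The nonparametric theory is less complete. The methods surveyed by Lafferty, Liu and Wasserman (2012) restrict either the distribution, to a Gaussian copula, or the graph, to a forest. Gao, Wang and Aragam (2025) study optimal rates for poly-forests. General pairwise log-densities are considered by Jeon and Lin (2006), Janofsky (2015), Sun, Kolar and Xu (2015) and Dong and Wang (2022). The selection guarantees in this line of work again rest on conditions of irrepresentable type. For density estimation with a known graph, Vandermeulen, Tai and Aragam (2025) obtain rates governed by the clique size.

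One could instead test each edge separately. Without assumptions this is impossible (Shah and Peters, 2020). Under smoothness assumptions, Neykov, Balakrishnan and Wasserman (2021) find minimax rates for a conditioning variable of low dimension. Here the conditioning variable has dimension $p-2$.

To our knowledge, the minimax rate of nonparametric selection for general graphs has remained open, even with pairwise interactions. We determine it for interactions of any order.

The starting point is an idea of van de Geer and Müller (2012), developed for generalized linear models. They replace the likelihood by a convex loss with unbiased score, and bound the prediction error by a contraction argument on an $\ell_1$-ball, with multipliers that need only a few moments. For selection they ask that the prediction error, a *squared* distance, lie below the noise level. Second-order terms in the score are then harmless. We show that this requirement can be met in the nonparametric graphical model, exactly at the optimal noise level.

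## 2. The Model and the Loss Function

Let $M_j$ denote integration over $x_j\in[0,1]$, and put $Q_j:=1-M_j$. The function $H:=\log\pi$ has the orthogonal decomposition
$$
H=\sum_{T\subset\{1,\ldots,p\}}\theta_T(x_T),\qquad \theta_T:=\prod_{j\in T}Q_j\prod_{j\notin T}M_j\,H .
$$
Throughout, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ refer to Lebesgue measure, and $Pf:=\mathbb Ef(X)$. Define
$$
H_j:=Q_jH=\sum_{T\ni j}\theta_T,\qquad \Theta_{jk}:=Q_jQ_kH=\sum_{T\supset\{j,k\}}\theta_T .
$$

**Definition 2.1.** The *strength* of the pair $\{j,k\}$ is $\kappa_{jk}:=\|\Theta_{jk}\|_2$.

A pair is an edge if and only if its strength is positive.

### 2.1 Smoothness and Sparsity

Fix $s>0$ and an integer $r$ with $2\le r\le p$. Let $\|\cdot\|_{(s)}$ be the Hölder norm. It is the largest sup-norm of the derivatives of order $0,\ldots,\lceil s\rceil-1$, plus the largest Hölder constant, with exponent $s-\lceil s\rceil+1$, of those of order $\lceil s\rceil-1$.

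**Condition A1.** We have $\theta_T=0$ for $|T|>r$, and
$$
\max_j\sum_{T\ni j}\|\theta_T\|_{(s)}\le L .
$$

**Condition A2.** For each pair $\{j,k\}$, the union of the sets $T\supset\{j,k\}$ with $\theta_T\ne0$ has at most $D$ elements, where $D\ge r$.

Neither condition bounds the degree of the graph. The positive constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on $s,r,L$, and also on $D$ where Condition A2 is used.

The strength has an intrinsic meaning.

**Lemma 2.1.** *Under Conditions A1 and A2, the conditional mutual information of $X_j$ and $X_k$ given all other variables is $\asymp\kappa_{jk}^2$.*

### 2.2 A Convex Loss

The function $\pi e^{-H_j}$ does not depend on $x_j$. Hence
$$
P(e^{-H_j}h)=0\quad\text{for all bounded }h\text{ with }M_jh=0. \tag{2.1}
$$
The convex loss $f\mapsto e^{-f(X)}$ therefore has an unbiased score at $H_j$, as a quasi-likelihood does. It is the interaction screening loss of Vuffray et al. (2016), used for continuous variables by Shah, Shah and Wornell (2021). A close relative appears in Jeon and Lin (2006).

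### 2.3 The Main Results

We observe $3n$ independent copies of $X$. They are split into three equal parts, with empirical measures $P_n$, $P_n'$ and $P_n''$. Fix $t\ge2$ and define
$$
\ell:=t+\log p,\qquad
\rho:=\max\Bigl\{\sqrt{\frac{\ell}{n}},\ \Bigl(\frac{\sqrt\ell}{n}\Bigr)^{2s/(4s+r)}\Bigr\}.
$$
We assume throughout that $\ell\le n$, so that $\rho\le1$.

Theorem 5.2 gives a selector which, with probability at least $1-e^{-t}$, has no false positives and finds all edges of strength at least $C\rho$. Theorem 6.1 shows that no selector can do this with $c\rho$ in place of $C\rho$. Thus, for small minimal strength $\kappa$, the sample size needed for exact recovery is of order
$$
\frac{\ell}{\kappa^2}+\frac{\sqrt\ell}{\kappa^{2+r/(2s)}} .
$$

### 2.4 Plan of the Paper

Section 3 contains examples. Section 4 bounds the prediction error, and Section 5 turns this bound into a selection result. The lower bound is in Section 6, computation is treated in Section 7, and Section 8 concludes. All proofs are in the Appendix.

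## 3. Examples of Graphical Models

### 3.1 Pairwise Interactions

For $r=2$, Condition A2 always holds with $D=2$. The graph is arbitrary, and $\kappa_{jk}=\|\theta_{\{j,k\}}\|_2$.

### 3.2 Graphs of Bounded Degree

Let the graph have maximal degree $d$ and cliques of size at most $r$. By the Hammersley–Clifford theorem, $H$ is a constant plus a sum of clique potentials. Suppose these have Hölder norm at most $L_0$. Each node lies in at most $2^d$ cliques, so Condition A1 holds with $L$ depending only on $d$ and $L_0$. Condition A2 holds with $D=\max\{d+1,r\}$. The degree affects the constants, but the exponent of $n$ involves only $s$ and $r$.

### 3.3 A Single Test of Conditional Independence

Take $p=r=D$ fixed. The conditions then only say that $\log\pi$ lies in a Hölder ball. Our results give the minimax separation rate $n^{-2s/(4s+p)}$ for testing whether $X_1$ and $X_2$ are independent given $X_3,\ldots,X_p$, in every dimension and for every smoothness.

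## 4. Bounds for the Prediction Error

Divide $[0,1]^T$ into cubes of side $1/m$, called cells. Let $\Pi_m$ be the orthogonal projection onto the functions that are, on each cell, polynomials of degree less than $\lceil s\rceil$ in each variable. We use two resolutions,
$$
m_0:=\lceil\rho^{-1/(2s)}\rceil,\qquad m_1:=\lceil\rho^{-1/s}\rceil .
$$
The definition of $\rho$ gives $\rho^{-r/(2s)}\le n\rho^2/\sqrt\ell$, and so
$$
\ell\le n\rho^2,\qquad m_0^r\lesssim n\rho^2,\qquad m_1^r\lesssim n^2\rho^4/\ell . \tag{4.1}
$$

Let $\{b_{T,i}\}_i$ be the basis of the range of $\Pi_{m_0}$ formed by products of Legendre polynomials. Each basis function is supported on one cell and has sup-norm one. With $K:=(2\lceil s\rceil)^rL$, define the $\ell_1$-ball
$$
\mathcal F_j:=\Bigl\{\sum_{T\ni j,\ |T|\le r}\ \sum_i\beta_{T,i}\,Q_jb_{T,i}:\ \ \sum_T\|\beta_T\|_\infty\le K\Bigr\}.
$$
Its members satisfy $M_jf=0$ and $\|f\|_\infty\le K':=2\lceil s\rceil^rK$.

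### 4.1 The Case of Pairwise Interactions

For $r=2$ we let $\hat f_j$ minimize $P_ne^{-f}$ over $\mathcal F_j$. The contraction argument bounds the prediction error $P(\hat f_j-H_j)^2$ by the sum of a stochastic term and a squared approximation error, of order
$$
\sqrt{\frac{m_0^r+\ell}{n}}+m_0^{-2s}\ \lesssim\ \rho .
$$
This is a special case of Theorem 4.1 below. As an estimation rate it is slow. However, balancing $\sqrt{m_0^r/n}$ against $m_0^{-2s}$ gives $n^{-2s/(4s+r)}$, which is the nonparametric *testing* rate of Ingster (1987). The slow rate is thus just what selection requires.

### 4.2 Interactions of General Order

For $r\ge3$ we must also keep the error from concentrating on a small range of values of a few variables. For $A\not\ni j$ with $|A|\le r-2$, define the local prediction error
$$
e_{j,A}(x_A):=\mathbb E\,(\hat f_j-H_j)^2(x_A,X_{-A}),
$$
where the expectation is over a new observation. For $A=\emptyset$ this is the usual prediction error.

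Let $\mathcal B_A$ be the set of functions $v(x_A)$ that are constant on cells of side $1/m_0$ and satisfy
$$
\|v\|_2\le1,\qquad\|v\|_\infty\le1/\rho .
$$
Let $\mathcal B_A^+$ consist of its nonnegative members. Define
$$
J(v):=\min_{g\in\mathcal F_j}P_n(ve^{-g}),\qquad
\Gamma_j(f):=\max_{A}\max_{v\in\mathcal B_A^+}\bigl\{P_n(ve^{-f})-J(v)\bigr\}.
$$
The estimator $\hat f_j$ is any element of $\mathcal F_j$ with
$$
\Gamma_j(\hat f_j)\le\min_{f\in\mathcal F_j}\Gamma_j(f)+\rho .
$$
For $r=2$ the weights are constants, and $\Gamma_j$ is the excess empirical risk. Minimizing the worst regret over a class of weights was proposed for distribution shift by Agarwal and Zhang (2022).

**Theorem 4.1.** *Assume Condition A1. With probability at least $1-e^{-t}/2$,*
$$
\|e_{j,A}\|_2\le C\rho\quad\text{for all }j\text{ and all }A\not\ni j\text{ with }|A|\le r-2. \tag{4.2}
$$

**Remark 4.1.** The weights may be as large as $1/\rho$, yet they cost only a constant factor. They play the part of the errors in van de Geer and Müller (2012), entering the contraction argument as multipliers with a bounded second moment.

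## 5. Graph Selection

Fix a pair $\{j,k\}$, write $Q:=Q_jQ_k$, and define the weight function
$$
W:=\exp(-M_k\hat f_j-M_j\hat f_k).
$$
Multiplying $\pi$ by $W$ approximately removes all interactions that contain exactly one of $j$ and $k$. For $T\supset\{j,k\}$ with $|T|\le r$, put
$$
w_T(x_T):=\int W\pi\,dx_{-T},\qquad \Lambda:=\Pi_{m_1}Q,\qquad a_T:=\Lambda w_T .
$$
The dependence on $\{j,k\}$ is suppressed in this notation.

### 5.1 The Case of Pairwise Interactions

Suppose $r=2$ and $\{j,k\}$ is not an edge. The error of $M_k\hat f_j$ does not depend on $x_k$, and the error of $M_j\hat f_k$ does not depend on $x_j$. The operator $Q$ annihilates the contribution of each error separately, so only their product remains. By the Cauchy–Schwarz inequality, this product is at most of the order of the prediction error.

There is thus no first-order term for an irrepresentable condition to control. The cancellation is a form of the double robustness known for odds ratio models (Tchetgen Tchetgen, Robins and Rotnitzky, 2010). Compare also Shah and Peters (2020).

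### 5.2 Interactions of General Order

For larger $T$, both errors depend on the variables in $T\setminus\{j,k\}$. This is where the local bound (4.2) is needed.

**Theorem 5.1.** *Assume Condition A1 and (4.2).*

*(i) If $\{j,k\}\notin\mathcal E_0$, then $\max_T\|a_T\|_2\le C\rho$.*

*(ii) If Condition A2 also holds, then $\max_T\|a_T\|_2\ge c\,\kappa_{jk}-C\rho$.*

It remains to estimate $\|a_T\|_2^2$. The operator $\Lambda$ is an orthogonal projection. Let $\{\phi_i\}$ be an orthonormal basis of its range, and write $[y]_\tau:=\max\{-\tau,\min\{y,\tau\}\}$. Put
$$
C_0:=4(2\lceil s\rceil^2)^re^{2K'+2rL},\qquad\tau:=C_0\,n\rho^2/\ell ,
$$
and define
$$
\hat a_T:=\sum_iP_n'(W\phi_i)\,\phi_i,\qquad
U_T:=P_n''\bigl(W\cdot\Lambda[\hat a_T]_{2\tau}\bigr).
$$
The selected graph is
$$
\hat{\mathcal E}:=\Bigl\{\{j,k\}:\ \max_{T\supset\{j,k\},\ |T|\le r}U_T>\lambda\rho^2\Bigr\}.
$$

Learning a test function on one subsample and evaluating it on another is a device of Kim and Ramdas (2024) and Lundborg et al. (2024). We truncate because plain quadratic statistics have heavy tails at very small error probabilities. For uniformity testing, this is discussed by Diakonikolas et al. (2018) and Gupta and Price (2022).

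**Theorem 5.2.** *Assume Condition A1. There is a constant $\lambda=\lambda(s,r,L)$ such that, with probability at least $1-e^{-t}$,*
$$
\hat{\mathcal E}\subset\mathcal E_0 .
$$
*If Condition A2 also holds, then on the same event $\hat{\mathcal E}$ contains every pair with $\kappa_{jk}\ge C\rho$. In particular, $\hat{\mathcal E}=\mathcal E_0$ when all edges have strength at least $C\rho$.*

**Remark 5.1.** The absence of false positives needs no lower bound on the strengths. Likewise, a strong edge is found however many weak edges surround it.

**Remark 5.2.** For fixed $t$ and $p$ polynomial in $n$, the rate $\rho$ is of smaller order than the rate $n^{-s/(2s+r)}$ for estimating a single potential. With Lipschitz pairwise potentials, for instance, these are $n^{-1/3}(\log p)^{1/6}$ and $n^{-1/4}$. The graph can therefore be recovered while the potentials on its edges are still too small to be estimated.

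## 6. A Lower Bound

**Theorem 6.1.** *There is a constant $c=c(s,r,L)>0$ with the following property. For every selector $\tilde{\mathcal E}$ based on $3n$ observations, there is a density satisfying Conditions A1 and A2 with $D=r$, all of whose edges have strength at least $c\rho$, such that*
$$
\mathbb P(\tilde{\mathcal E}\ne\mathcal E_0)>e^{-t}.
$$

**Remark 6.1.** The proof uses Ingster's mixture method. Rates of this form are familiar from Gaussian white noise models; see Ingster and Lepski (2003) and Comminges and Dalalyan (2012). There the components are observed with independent noise. Theorem 5.2 shows that conditioning on $p-2$ dependent variables with unknown law does not change the rate.

## 7. Computation

For $r=2$, the estimator $\hat f_j$ solves a convex program of polynomial size. For $r\ge3$, the maximization over $v$ in $\Gamma_j$ is not a concave problem. We relax it with Grothendieck's inequality, in the manner of Alon and Naor (2006).

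Fix $j$ and $A$, and let $q$ run over the cells of side $1/m_0$ in $[0,1]^A$. Let $\mathcal Y_A$ be the convex hull of all functions
$$
Y=\sum_{q,i}(\alpha_q\cdot\gamma_i)\,1_q\,Q_jb_{T,i}. \tag{7.1}
$$
Here $T\ni j$ with $|T|\le r$, and $\alpha_q,\gamma_i$ are Euclidean vectors with $\sum_q|\alpha_q|1_q\in\mathcal B_A$ and $|\gamma_i|\le K$. For $v\in\mathcal B_A^+$, define
$$
\tilde J_A(v):=\min\bigl\{P_n(ve^{-Y/v}):\ Y\in\mathcal Y_A,\ |Y|\le K'v\text{ on the first subsample}\bigr\},
$$
with $ve^{-Y/v}:=0$ where $v=0$.

**Theorem 7.1.** *Theorems 4.1 and 5.2 remain true when $J$ is replaced by $\tilde J_A$. For fixed $s,r,L$, the resulting selector can be computed in time polynomial in $n$ and $p$.*

## 8. Conclusion

Under Conditions A1 and A2, the minimax rate of graph selection is $\rho$, for every smoothness, interaction order and confidence level considered. The upper bound needs only a slow rate for the prediction error, because this error enters the selection statistic as a second-order term.

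The selector uses $s$, $r$ and $L$, and we have not addressed adaptation to them. Our constants grow exponentially with $L$ and have not been optimized. For $r\ge3$ without Condition A2 there are still no false positives, but we do not determine the detection rate.

## Appendix: Proofs

### A.1 Preliminaries

**Densities.** The terms of $H$ that involve $x_B$ have total sup-norm at most $|B|L$. The conditional density of $X_B$ given $X_{-B}$ therefore satisfies
$$
e^{-2|B|L}\le\pi(x_B\mid x_{-B})\le e^{2|B|L}. \tag{A.1}
$$
By averaging, the same bounds hold given any subset of the other variables, including the empty one.

**Piecewise polynomials.** The Legendre coefficients of $\Pi_mh$ are at most $(2\lceil s\rceil)^r\|h\|_\infty$ in absolute value. Together with Taylor's theorem on each cell, this gives
$$
\|\Pi_mh\|_\infty\le(2\lceil s\rceil^2)^r\|h\|_\infty,\qquad
\|h-\Pi_mh\|_\infty\lesssim m^{-s}\|h\|_{(s)}. \tag{A.2}
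$$
The operator $\Pi_m$ is a tensor product of orthogonal projections that fix the constants, so it commutes with each $M_j$.

**Contraction** (Ledoux and Talagrand, 1991, Theorem 4.12). Let $\epsilon_i$ be independent random signs, and let $\varphi_i$ be 1-Lipschitz with $\varphi_i(0)=0$. For bounded $\mathcal U\subset\mathbb R^n$ and convex increasing $\Psi\ge0$,
$$
\mathbb E\Psi\Bigl(\tfrac12\sup_{u\in\mathcal U}\Bigl|\sum_i\epsilon_i\varphi_i(u_i)\Bigr|\Bigr)\le
\mathbb E\Psi\Bigl(\sup_{u\in\mathcal U}\Bigl|\sum_i\epsilon_iu_i\Bigr|\Bigr).
$$

**Concentration** (Talagrand's inequality; see Massart, 2000). Let $Z:=\sup_g|(P_n-P)g|$, where $g$ runs over a separable class with $|g|\le b$ and $Pg^2\le\sigma^2$. There is a universal $C$ such that, with probability at least $1-e^{-y}$,
$$
Z\le2\mathbb EZ+C\bigl(\sigma\sqrt{y/n}+by/n\bigr). \tag{A.3}
$$
For a single function and $y\ge1$, the term $\mathbb EZ\le\sigma/\sqrt n$ can be absorbed in the next one.

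**Lemma A.1.** *Let $\mathcal G$ be the absolutely convex hull of $N$ functions bounded by one. Let $\varphi$ be 1-Lipschitz with $\varphi(0)=0$, and let the function $V$ satisfy $|V|\le1/\rho$ and $PV^2\le1$. Then, with probability at least $1-e^{-y}$,*
$$
Z:=\sup_{f\in\mathcal G}\bigl|(P_n-P)(V\varphi(f))\bigr|\le4\rho+\frac{4(y+\log 2N)}{n\rho}.
$$

*Proof.* Write $V_i$ and $f_i$ for the values at the $i$th observation. We symmetrize, and then apply contraction conditionally on the data. Here $u_i=V_if_i$ and $\varphi_i(u)=V_i\varphi(u/V_i)$, with $\varphi_i=0$ if $V_i=0$. This gives
$$
\mathbb Ee^{n\rho Z/4}
\le\mathbb E\exp\Bigl(\frac\rho2\sup_f\Bigl|\sum_i\epsilon_iV_i\varphi(f_i)\Bigr|\Bigr)
\le\mathbb E\exp\Bigl(\rho\sup_f\Bigl|\sum_i\epsilon_iV_if_i\Bigr|\Bigr).
$$
The last supremum is attained at one of the $N$ generating functions. Since $\cosh u\le1+u^2$ for $|u|\le1$, the right side is at most $2N(P\cosh\rho V)^n\le2Ne^{n\rho^2}$. Markov's inequality finishes the proof. ∎

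### A.2 Proof of Theorem 4.1

*Step 1: the empirical process.* Let $\Delta$ be the supremum of the three quantities
$$
|(P_n-P)(ve^{-f})|,\qquad|(P_n-P)(ve^{-H_j}f)|,\qquad|(P_n-P)(ve^{-H_j}(1+H_j))|
$$
over all $j$, $A$, $v\in\mathcal B_A$ and $f\in\mathcal F_j$. The last two are needed only for Theorem 7.1.

The set $\mathcal F_j$ is the absolutely convex hull of the functions $K\sum_i\sigma_iQ_jb_{T,i}$, where $T\ni j$, $|T|\le r$ and $\sigma_i=\pm1$. These are bounded by $K'$. By (4.1), their number $N$ satisfies
$$
\log N\lesssim\log p+m_0^r\lesssim n\rho^2 .
$$

The set $\mathcal B_A$ is the unit ball of a norm in dimension $m_0^{|A|}$. It has a $1/2$-net in this norm with at most $5^{m_0^r}$ elements. The supremum of any seminorm over the ball is at most twice its maximum over the net. Moreover, $Pv^2\lesssim1$ by (A.1).

For each $j$, $A$ and $v$ in the net, we apply Lemma A.1 after rescaling by constants. For the first quantity we write $ve^{-f}=v+v(e^{-f}-1)$ and use that the exponential is Lipschitz on $[-K',K']$. For the second we take the multiplier $ve^{-H_j}$ and $\varphi(u)=u$. Terms not involving $f$ correspond to the single generating function $1$. The union bound requires only $y\lesssim\ell+m_0^r\lesssim n\rho^2$. Hence
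$$
\Delta\lesssim\rho
$$
with probability at least $1-e^{-t}/2$. We work on this event.

*Step 2: weighted prediction errors.* Let $v\in\mathcal B_A^+$, $f\in\mathcal F_j$ and $\delta:=f-H_j$. Since $j\notin A$, we have $M_j(v\delta)=0$. By (2.1) and the boundedness of $\delta$ and $H_j$,
$$
P(ve^{-f})-P(ve^{-H_j})=P\bigl(ve^{-H_j}(e^{-\delta}-1+\delta)\bigr)\asymp P(v\delta^2). \tag{A.4}
$$

The function $f^*:=\sum_{T\ni j}\Pi_{m_0}\theta_T$ belongs to $\mathcal F_j$, and $\|f^*-H_j\|_\infty^2\lesssim\rho$ by (A.2). As $Pv\lesssim1$, it follows that
$$
P(ve^{-f^*})\le P(ve^{-H_j})+C\rho. \tag{A.5}
$$
By (A.4) we also have
$$
P(ve^{-H_j})-3\Delta\le J(v)\le P_n(ve^{-f^*}). \tag{A.6}
$$
No other property of $J$ will be used.

By (A.5) and the lower bound in (A.6), $\Gamma_j(f^*)\lesssim\rho$. Thus $\Gamma_j(\hat f_j)\lesssim\rho$. The upper bound in (A.6) now gives
$$
P(ve^{-\hat f_j})\le J(v)+\Gamma_j(\hat f_j)+\Delta\le P(ve^{-H_j})+C\rho .
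$$
By (A.4) and (A.1),
$$
\int v\,e_{j,A}\,dx_A\lesssim\rho\quad\text{for all }v\in\mathcal B_A^+. \tag{A.7}
$$

*Step 3: duality.* Let $\bar e$ be obtained by averaging $e_{j,A}$ over each cell. Then $\|\bar e\|_\infty\lesssim1$. If $\bar e\neq0$, insert $v=\bar e/\max\{\|\bar e\|_2,\rho\|\bar e\|_\infty\}$ in (A.7). This yields
$$
\|\bar e\|_2^2\lesssim\rho\max\{\|\bar e\|_2,\rho\},
$$
so that $\|\bar e\|_2\lesssim\rho$.

For fixed $x_{-A}$, the function $\hat f_j-f^*$ is a polynomial of bounded degree in $x_A$ on each cell. Its square is therefore at most a constant times the cell average of its square. Using $(f^*-H_j)^2\lesssim\rho$ and integrating over $X_{-A}$, we get $e_{j,A}\lesssim\bar e+\rho$ pointwise. This proves (4.2). ∎

### A.3 Proof of Theorem 5.1

We can write
$$
\pi=\exp(M_kH_j+M_jH_k+\Theta_{jk})\,\chi ,
$$
where $\chi$ depends on neither $x_j$ nor $x_k$. Put
$$
\eta_j:=M_k(H_j-\hat f_j),\qquad\eta_k:=M_j(H_k-\hat f_k),\qquad\pi^0:=e^{\eta_j+\eta_k}\chi .
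$$
Then $W\pi=e^{\Theta_{jk}}\pi^0$. All exponents are bounded, so $\pi^0\asymp\chi\asymp\pi$. Let $w_T^0:=\int\pi^0dx_{-T}$ and $A:=T\setminus\{j,k\}$.

The operator $Q$ annihilates $\chi$, $e^{\eta_j}\chi$ and $e^{\eta_k}\chi$, because each is free of $x_j$ or of $x_k$. Hence $Qw_T^0=QG$, where
$$
G:=\int(e^{\eta_j}-1)(e^{\eta_k}-1)\,\chi\,dx_{-T}.
$$
By (A.1), $\chi$ is at most a constant times the density of $X_{-T}$. The Cauchy–Schwarz inequality gives
$$
G(x_T)^2\lesssim\mathbb E\,\eta_j^2(x_T,X_{-T})\cdot\mathbb E\,\eta_k^2(x_T,X_{-T}).
$$
The first factor is free of $x_k$ and the second is free of $x_j$, so the integral over $(x_j,x_k)$ factorizes. By Jensen's inequality and (A.1),
$$
\int\mathbb E\,\eta_j^2(x_T,X_{-T})\,dx_j
\le\iint\mathbb E\,(\hat f_j-H_j)^2(x_T,X_{-T})\,dx_j\,dx_k
\lesssim e_{j,A}(x_A).
$$
The same holds for $k$. Using (4.2), we conclude that
$$
\|Qw_T^0\|_2^2\le\|G\|_2^2\lesssim\int e_{j,A}\,e_{k,A}\,dx_A\lesssim\rho^2. \tag{A.8}
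$$
For a non-edge, $w_T=w_T^0$, and (i) follows.

For (ii), write $\Theta:=\Theta_{jk}$ and $\kappa:=\kappa_{jk}$. We may assume $\kappa\ge\rho$. By Condition A2 and (A.1), $P\Theta^2\asymp\kappa^2$. The sums below run over the at most $2^D$ sets $T\supset\{j,k\}$ with $\theta_T\ne0$. These satisfy $Q\theta_T=\theta_T$, and by orthogonality $\sum_T\|\theta_T\|_2\le2^{D/2}\kappa$. Therefore (A.8) gives
$$
\sum_T\langle w_T,\theta_T\rangle
=\int\Theta(e^\Theta-1)\pi^0+\sum_T\langle Qw_T^0,\theta_T\rangle
\ge c\kappa^2-C\rho\kappa .
$$

Next, $|w_T-w_T^0|\lesssim\int|\Theta|\pi\,dx_{-T}$, so $\|w_T-w_T^0\|_2^2\lesssim P\Theta^2$. With (A.8), this shows $\|Qw_T\|_2\lesssim\kappa$. By (A.2) and Condition A1,
$$
\sum_T|\langle w_T-a_T,\theta_T\rangle|
=\sum_T|\langle Qw_T,\theta_T-\Pi_{m_1}\theta_T\rangle|
\lesssim\kappa\,m_1^{-s}\le\kappa\rho .
$$
Combining the last two displays, we find
$$
2^{D/2}\kappa\max_T\|a_T\|_2\ge\sum_T\langle a_T,\theta_T\rangle\ge c\kappa^2-C\rho\kappa .
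$$
Division by $\kappa$ proves (ii). ∎

### A.4 Proof of Theorem 5.2

**Lemma A.2.** *Assume Condition A1. Conditionally on the first subsample, with probability at least $1-e^{-t}/2$, all pairs $\{j,k\}$ and all $T\supset\{j,k\}$ with $|T|\le r$ satisfy*
$$
\bigl|U_T-\|a_T\|_2^2\bigr|\lesssim\rho\|a_T\|_2+\rho^2 .
$$

*Proof.* There are $\lesssim p^r$ choices of $(j,k,T)$, and we apply (A.3) three times to each. A value $y\asymp\ell$ thus suffices for the union bound. Fix one choice and drop the index $T$.

We have $W\le e^{2K'}$. By (A.1), (A.2) and (4.1), $\|a\|_\infty\le C_0\le\tau$. Put $\xi:=\hat a-a$. For bounded $h$,
$$
\langle h,\xi\rangle=(P_n'-P)(W\Lambda h),\qquad
P(W\Lambda h)^2\lesssim\|h\|_2^2,\qquad
\|W\Lambda h\|_\infty\lesssim\|h\|_\infty. \tag{A.9}
$$
Let $R_0:=\rho^2\sqrt{n/\ell}$, and note that $R_0\ge\rho$. By (4.1),
$$
\mathbb E\|\xi\|_2^2\le\frac1n\sum_iP(W\phi_i)^2\lesssim\frac{m_1^r}{n}\lesssim R_0^2 .
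$$

*The effect of truncation.* For $R:=C_1R_0$ with $C_1\ge1$, define
$$
Z:=\sup\{\langle h,\xi\rangle:\ \|h\|_2\le R,\ \|h\|_\infty\le\tau\}.
$$
By (A.3) and (A.9),
$$
Z\lesssim RR_0+R\sqrt{\ell/n}+\tau\ell/n\lesssim RR_0,
$$
with constants not depending on $C_1$. We fix $C_1$ so large that this implies $Z\le R^2$.

Then $\|[\xi]_\tau\|_2\le R$. Otherwise $h=R[\xi]_\tau/\|[\xi]_\tau\|_2$ would be admissible, and it would give $\langle h,\xi\rangle\ge R\|[\xi]_\tau\|_2>R^2$. It follows that $h=\tau\,\mathrm{sign}(\xi)1\{|\xi|>\tau\}$ is admissible, and hence
$$
\int|\xi|\,1\{|\xi|>\tau\}\le R^2/\tau\lesssim\rho^2 .
$$
Let $\hat h:=[\hat a]_{2\tau}$. Because $|a|\le\tau$, we have pointwise
$$
|\hat h-\hat a|\le|\xi|\,1\{|\xi|>\tau\},\qquad|\hat h|\le|a|+2|[\xi]_\tau| .
$$
Consequently $|\langle a,\hat h-\hat a\rangle|\lesssim\rho^2$ and $\|\hat h\|_2\le\|a\|_2+2R$.

*The two linear terms.* Applying (A.3) to the single function $Wa$ gives $|\langle a,\xi\rangle|\lesssim\rho\|a\|_2+\rho^2$. Thus
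$$
\bigl|\langle a,\hat h\rangle-\|a\|_2^2\bigr|\lesssim\rho\|a\|_2+\rho^2 .
$$
Finally, condition on the second subsample as well. The mean of $U$ is then $\langle w,\Lambda\hat h\rangle=\langle a,\hat h\rangle$. By (A.3) and (A.9),
$$
|U-\langle a,\hat h\rangle|\lesssim(\|a\|_2+R)\sqrt{\ell/n}+\tau\ell/n\lesssim\rho\|a\|_2+\rho^2 .
$$
This proves the lemma. ∎

With probability at least $1-e^{-t}$, both (4.2) and the conclusion of Lemma A.2 hold. The latter implies
$$
\tfrac12\|a_T\|_2^2-C\rho^2\le U_T\le2\|a_T\|_2^2+C\rho^2 .
$$
By Theorem 5.1(i), there is $\lambda=\lambda(s,r,L)$ such that $U_T\le\lambda\rho^2$ for all non-edges and all $T$. By Theorem 5.1(ii), $\max_TU_T>\lambda\rho^2$ whenever $\kappa_{jk}/\rho$ exceeds a sufficiently large constant. ∎

### A.5 Proof of Theorem 6.1

*The densities.* Take a nonzero smooth function $\psi_0$, compactly supported in $(0,1)$, with $\int\psi_0=0$ and $|\psi_0|\le1$. Put $\psi(y):=\prod_{i=1}^r\psi_0(y_i)$. For an integer $m\ge1$ and signs $\sigma_q$ indexed by $q\in\{0,\ldots,m-1\}^r$, let
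$$
\psi_\sigma(y):=\sum_q\sigma_q\psi(my-q).
$$
Choose $B:=\lfloor p/r\rfloor$ disjoint sets $S_1,\ldots,S_B$ of size $r$. For $0<\gamma\le1/2$, define
$$
\pi_{b,\sigma}(x):=1+\gamma\psi_\sigma(x_{S_b}).
$$

The function $\log\pi_{b,\sigma}$ is a sum of disjointly supported dilates of $\log(1\pm\gamma\psi)$. Its derivatives of order $i\le\lceil s\rceil$ are $\lesssim\gamma m^i$, so its Hölder norm is $\lesssim\gamma m^s$. The operators $M_j$ do not increase this norm. Thus Condition A1 holds if $\gamma m^s\le c_1$, for a suitable $c_1\le1/2$. We take
$$
\gamma:=\varepsilon\rho,\qquad m:=\lfloor(c_1/\gamma)^{1/s}\rfloor,
$$
where $\varepsilon\le c_1$ is chosen below. Condition A2 holds with $D=r$.

Since $|\log(1+u)-u|\le u^2$ for $|u|\le1/2$, and $\psi_\sigma$ integrates to zero in each variable,
$$
\|\theta_{S_b}\|_2\ge(\gamma-\gamma^2)\|\psi\|_2\ge\gamma\|\psi\|_2/2 .
$$
The edges are therefore exactly the pairs in $S_b$, and each has strength at least $\varepsilon\rho\|\psi\|_2/2$. The uniform density also belongs to the class, and its graph is empty.

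*The mixture.* Let $\mathbb P_0$ be the law of the sample under the uniform density. Let $Z_b$ be the likelihood ratio of the sample under $\pi_{b,\sigma}$, averaged over uniform signs $\sigma$. Under $\mathbb P_0$, the $Z_b$ are independent with mean one. With $N:=m^r$,
$$
\mathbb E_0Z_b^2
=\mathbb E_{\sigma,\sigma'}\Bigl(1+\frac{\gamma^2\|\psi\|_2^2}{N}\sum_q\sigma_q\sigma_q'\Bigr)^{3n}
\le\cosh^N\Bigl(\frac{3n\gamma^2}{N}\Bigr)
\le\exp\min\Bigl\{3n\gamma^2,\frac{9n^2\gamma^4}{N}\Bigr\}.
$$
If $\rho=\sqrt{\ell/n}$, the first term in the minimum equals $3\varepsilon^2\ell$. Otherwise the second is $\lesssim n^2\gamma^{4+r/s}=\varepsilon^{4+r/s}\ell$.

Since $t\ge2$ and $B\ge\max\{1,p/(2r)\}$, we have $\log(Be^t/2)\gtrsim\ell$. For a small enough constant $\varepsilon$, it follows that $\mathbb E_0Z_b^2\le Be^t/2$. The average $\bar Z:=B^{-1}\sum_bZ_b$ then has variance at most $e^t/2$.

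If $\mathbb P_0(\tilde{\mathcal E}\ne\emptyset)>e^{-t}$, we are done. If not, the Cauchy–Schwarz inequality gives
$$
\mathbb E_0\bigl(\bar Z\,1\{\tilde{\mathcal E}\ne\emptyset\}\bigr)\le e^{-t}+2^{-1/2}<1-e^{-t}.
$$
So under some $\pi_{b,\sigma}$, the selector returns the empty graph with probability greater than $e^{-t}$. The argument applies equally to any test of the uniform density against these alternatives, as used in Section 3.3. ∎

### A.6 Proof of Theorem 7.1

*The statistical guarantee.* It suffices to verify (A.6) for $\tilde J_A$. Taking one-dimensional vectors in (7.1) shows that $vf^*\in\mathcal Y_A$. This gives the upper bound.

For the lower bound we use Grothendieck's inequality. For a real matrix $(z_{qi})$ and vectors $u_q,u_i'$ of length at most one,
$$
\sum_{q,i}z_{qi}(u_q\cdot u_i')\le2\max_{\sigma_q,\sigma_i'=\pm1}\sum_{q,i}z_{qi}\sigma_q\sigma_i' ;
$$
see Krivine (1979) for the constant. For $Y$ as in (7.1), apply this with $z_{qi}:=K|\alpha_q|P_n(e^{-H_j}1_qQ_jb_{T,i})$. Using (2.1), we obtain
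$$
P_n(e^{-H_j}Y)\le2\sup_{v'\in\mathcal B_A,\ g\in\mathcal F_j}P_n(e^{-H_j}v'g)\le2\Delta .
$$
The bound extends to the convex hull $\mathcal Y_A$. By convexity of the exponential function,
$$
ve^{-Y/v}\ge e^{-H_j}\bigl(v(1+H_j)-Y\bigr).
$$
Since $P(ve^{-H_j}H_j)=0$, we get $\tilde J_A(v)\ge P(ve^{-H_j})-3\Delta$, as required.

*The running time.* The constraints in (7.1) are linear in the Gram matrix of the vectors. The convex hull over $T$ is obtained by using one Gram matrix for each $T$, and scaling its constraints by weights that sum to one. So $\mathcal Y_A$ has a semidefinite description of polynomial size.

The function $(v,Y)\mapsto ve^{-Y/v}$ is convex, and it is Lipschitz on the cone $|Y|\le K'v$. For each of the polynomially many sets $A$, the joint maximization of $P_n(ve^{-f}-ve^{-Y/v})$ over $(v,Y)$ is therefore a concave problem of polynomial size. A strictly feasible point is given by $v=1/2$ and Gram matrices equal to small multiples of the identity. The ellipsoid method solves this problem to any inverse polynomial accuracy in polynomial time (Grötschel, Lovász and Schrijver, 1988).

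An approximate maximizer supplies an approximate value and subgradient of the relaxed $\Gamma_j$. This function is convex in the coefficients $\beta$, and its Lipschitz constant and the diameter of its domain are polynomially bounded. Since $\rho\ge n^{-1/2}$, the projected subgradient method finds $\hat f_j$ in polynomial time.

Finally, there are $\lesssim p^r$ statistics $U_T$. By (4.1), each involves $\lesssim n^2$ cells in dimension at most $r$. They can be evaluated to accuracy $\rho^2$ by quadrature, which changes only the constant in Lemma A.2. ∎

### A.7 Proof of Lemma 2.1

Let $\mu$ and $\nu$ be densities on $[0,1]^2$ that are bounded above and below by constants. With $u:=\log(\mu/\nu)$,
$$
\mathrm{KL}(\mu,\nu)=\int\mu\,(e^{-u}-1+u)\asymp\int u^2 .
$$
Fix the values of all variables other than $X_j$ and $X_k$, and let $\mu$ be the conditional density of $(X_j,X_k)$. Its mutual information is the minimum of $\mathrm{KL}(\mu,\nu)$ over product densities $\nu$, attained at the product of the marginals.

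For this minimizer, $Q_jQ_ku=\Theta_{jk}$. The mutual information is thus $\gtrsim\iint\Theta_{jk}^2\,dx_j\,dx_k$. For the reverse inequality, take $\nu\propto\exp(M_kH_j+M_jH_k)$. Then $u=\Theta_{jk}-\log\int\nu e^{\Theta_{jk}}$, so $\int u^2\lesssim\iint\Theta_{jk}^2\,dx_j\,dx_k$.

It remains to average over the conditioning variables. By Condition A2, at most $D-2$ of them enter $\Theta_{jk}$, and by (A.1) their joint density is $\asymp1$. ∎
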